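\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{The length spectrum determines the volume\\ in pinched negative curvature}
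\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the unmarked length spectrum determines the dimension, the volume and the Liouville entropy within the class of closed negatively curved manifolds that are strictly $(1-2/n)^2$-pinched, where $n$ is the dimension. This class contains the strictly $1/9$-pinched three-manifolds and the strictly $1/4$-pinched four-manifolds. No genericity or analyticity is assumed. The result follows from a Weyl law for the zeros of the Ruelle $\zeta$-function, which holds for all contact Anosov flows satisfying a gap condition. As an application, in dimensions at least three, only finitely many diffeomorphism types in this class share a given length spectrum.
\end{abstract}

\tableofcontents

\section{Introduction}

The length spectrum of a closed negatively curved manifold is the list of the lengths of its oriented primitive closed geodesics, with multiplicities, and with no record of their homotopy classes. Weyl's law recovers the volume of a manifold from the eigenvalues of its Laplacian. In this paper, we recover it from the length spectrum, under an explicit pinching condition.

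\subsection*{Background and motivation}

The length spectrum does not determine the metric, even for hyperbolic surfaces \cite{Vigneras}. Sarnak \cite{Sarnak} conjectured that, in negative curvature, it leaves only finitely many possibilities. A basic problem in this direction is the following.

\begin{question}\label{q volume}
Do closed negatively curved manifolds with the same length spectrum have the same volume?
\end{question}

For hyperbolic manifolds, the Selberg trace formula gives a positive answer; see \cite{Kelmer}. Multiplicities are needed, since manifolds of different volumes can have the same set of lengths \cite{LMNR}. In variable curvature, most work concerns the \emph{marked} length spectrum; see Section 3.3 of \cite{CK}. Hamenst\"adt \cite{Hamenstadt} proved that equal marked length spectra give equal volumes if one of the two geodesic flows has a $C^1$ Anosov splitting, and Butt \cite{Butt} made this quantitative. Guillarmou and Lefeuvre \cite{GL} proved that the marked length spectrum determines the metric locally. In these results, the marking provides a conjugacy between the two flows. There is no such conjugacy in Question \ref{q volume}.

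What the length spectrum does provide is the Ruelle $\zeta$-function
\begin{equation}\label{eq zeta}
\zeta(s) := \prod_{\gamma}\bigl(1-e^{-s\ell(\gamma)}\bigr),
\end{equation}
where $\gamma$ runs over the primitive closed orbits of the flow, and $\ell(\gamma)$ is the period. This function continues meromorphically to $\C$ \cite{GLP, DZ16, BWS}. For an oriented surface, its order at zero gives the genus \cite{DZ17}. We use its zeros of large imaginary part.

The closest earlier work is by Faure and Tsujii. In \cite{FT17}, they proved a Weyl law for the zeros of the semiclassical $\zeta$-function. That function involves the linearised Poincar\'e maps of the closed orbits as well as their periods. In \cite{FT24}, they showed that the resonances of a contact Anosov flow, acting on a smooth vector bundle, lie in vertical bands, and that isolated bands obey a Weyl law. (See also \cite{CG} for flows in dimension three.) The function \eqref{eq zeta} is governed by bundles of differential forms. In the middle degree, the bands of \cite{FT24} overlap, even in constant curvature. The zeros we need come from a line sub-bundle that is only H\"older continuous in general.

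\subsection*{Method and results}

All manifolds are smooth, closed and connected. We call a Riemannian manifold of dimension $n\geq 2$ \emph{sufficiently pinched} if its sectional curvatures lie in an interval $[-\lambda_2^2,-\lambda_1^2]$, where
\begin{equation}\label{eq pinching}
0<\lambda_1\leq\lambda_2 \qquad\text{and}\qquad (n-2)\lambda_2<n\lambda_1 .
\end{equation}

\begin{theorem}\label{thm intro}
Two sufficiently pinched manifolds with the same length spectrum have the same dimension, the same volume and the same Liouville entropy.
\end{theorem}

The numbers $\lambda_1$ and $\lambda_2$ may differ for the two manifolds, which are not assumed to be homotopy equivalent. The volume is given by a formula. If $\frac12((n-2)\lambda_2-\lambda_1)<\sigma<\frac12(n-1)\lambda_1$, then
\begin{equation}\label{eq vol formula}
\vol(M)=\frac{n(2\pi)^n}{2\vol(S^{n-1})}\lim_{T\to\infty}\frac{\#\{s;\ \zeta(s)=0,\ \Real s>\sigma,\ |\Imag s|\leq T\}}{T^n}.
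\end{equation}
Zeros, eigenvalues and resonances are always counted with algebraic multiplicity.

Theorem \ref{thm intro} answers Question \ref{q volume} for sufficiently pinched manifolds. We do not settle the question without pinching in dimensions $n\geq 3$; see Remark \ref{rem no gap}. The general statements, for contact Anosov flows, are Theorems \ref{thm Weyl} and \ref{thm inverse}. They also apply near every negatively curved locally symmetric metric. A finiteness and compactness result is given in Corollary \ref{cor finite}.

The proof takes the scalar case of the results of Faure and Tsujii as input, and then works modulo compact operators. In that quotient, a transfer operator can be multiplied by functions that are differentiable only along the flow, such as the projection onto the H\"older line bundle. This lets us show that the zeros in \eqref{eq vol formula} are, up to finitely many, the eigenvalues of a bounded perturbation of a scalar model (Proposition \ref{prop model}). They can then be counted by a Tauberian argument.

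\section{A Weyl law for the Ruelle $\zeta$-function}\label{sec Weyl}

In this section we state the Weyl law and derive it, and the inverse result for flows, from Theorem \ref{thm bundle} on resonances. That theorem is proved in Sections \ref{sec compact} and \ref{sec band}.

\subsection{The gap condition}

Let $N$ be a manifold of dimension $2d+1\geq 3$ with a contact form $\alpha$. Suppose that the flow $\varphi$ of the Reeb vector field $X$ is Anosov, and write $\ker\alpha=E_u\oplus E_s$. Let $\vol(N)$ be the total mass of $\alpha\wedge(d\alpha)^d/d!$, and $\mu$ the corresponding probability measure. It is ergodic for $\varphi$ \cite{Anosov}. For a function $f$ on $N$, put
\[
S_tf:=\int_0^t f\circ\varphi_{-\tau}\,d\tau .
\]

Fix a smooth Riemannian metric on $N$. For $t\geq 0$, let $J_t(x)$ be the product, and $m_t(x)$ the smallest, of the singular values of
\[
T\varphi_t\colon E_u(\varphi_{-t}x)\to E_u(x).
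\]
Then $J_t=e^{S_tV}$ for a continuous function $V$, and all derivatives $X^jV$ are continuous. By Pesin's formula, the entropy of $\mu$ is $h_\mu=\int_N V\,d\mu$.

For a continuous real function $W$, define
\[
\begin{split}
\gamma_0^+(W)&:=\lim_{t\to\infty}\tfrac1t\log\max_N\bigl(e^{S_tW}J_t^{-1/2}\bigr);\\
\gamma_0^-(W)&:=\lim_{t\to\infty}\tfrac1t\log\min_N\bigl(e^{S_tW}J_t^{-1/2}\bigr);\\
\gamma_1^+(W)&:=\lim_{t\to\infty}\tfrac1t\log\max_N\bigl(e^{S_tW}J_t^{-1/2}m_t^{-1}\bigr).
\end{split}
\]
The limits exist by subadditivity. They are $1$-Lipschitz in $W$ for the supremum norm. The function $\gamma_0^-$ is concave, and $\gamma_1^+$ is convex.

\begin{definition}\label{def gap}
Let $\beta_0:=\gamma_0^-(V)$ and $\beta_1:=\gamma_1^+(V)$. These are the exponential growth rates of $\min J_t^{1/2}$ and $\max (J_t^{1/2}/m_t)$. The flow satisfies the \emph{gap condition} if $\beta_1<\beta_0$.
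\end{definition}

Note that $\beta_0\leq h_\mu/2$. For a multiset $Z\subset\C$, let $Z_T:=\{s\in Z;\ |\Imag s|\leq T\}$. We call $Z$ \emph{Weyl distributed} if, as $T\to\infty$,
\begin{equation}\label{eq Weyl count}
\#Z_T\sim c_NT^{d+1},\qquad\text{where}\quad c_N:=\frac{2\vol(N)}{(d+1)(2\pi)^{d+1}},
\end{equation}
and
\begin{equation}\label{eq Weyl conc}
\frac1{\#Z_T}\sum_{s\in Z_T}\bigl|\Real s-h_\mu/2\bigr|\to0 .
\end{equation}
These properties are not affected by changing finitely many points of $Z$.

\begin{theorem}\label{thm Weyl}
Suppose that $\beta_1<\sigma<\beta_0$. Then $\zeta$ has finitely many poles in the half-plane $\Real s>\sigma$, and its zeros there are Weyl distributed.
\end{theorem}

\subsection{Reduction to resonances}

Let $F\to N$ be a smooth complex vector bundle, and $\Phi$ a smooth linear flow on $F$ that covers $\varphi$. Define a first order operator $A$ on sections by $(e^{tA}u)(x)=\Phi_t(u(\varphi_{-t}x))$. For $\Real s$ large, we have the resolvent $\int_0^\infty e^{-st}e^{tA}\,dt$. It continues meromorphically to $\C$ as a map from smooth sections to distributions \cite{DZ16}. Its poles are the \emph{resonances} of $\Phi$, and the multiplicity of a resonance is the rank of the residue.

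We call a continuous invariant sub-bundle $F'\subset F$ \emph{subordinate} if there is a $C>0$ such that $\Phi_t\colon F'_{\varphi_{-t}x}\to F'_x$ has norm at most $CJ_t(x)/m_t(x)$, for all $x\in N$ and $t\geq0$.

\begin{theorem}\label{thm bundle}
Let $Z$ be the multiset of resonances of $\Phi$ with $\Real s>\sigma$.
\begin{enumerate}
\item[(a)] For every $\sigma\in\R$, we have $\#Z_T=O(T^{d+1})$.
\item[(b)] If $\beta_1<\sigma<\beta_0$ and $F$ is subordinate, then $Z$ is finite.
\item[(c)] Suppose that $\beta_1<\sigma<\beta_0$ and $F=\C e\oplus F'$, where $F'$ is subordinate and $e$ is a continuous, nowhere vanishing section with $\Phi_t(e(\varphi_{-t}x))=J_t(x)e(x)$. Then $Z$ is Weyl distributed.
\end{enumerate}
\end{theorem}

Bounds as in part (a) are known \cite{DDZ, FT23}. We include a proof because it takes only a few lines in our setting.

\begin{proof}[Proof of Theorem \ref{thm Weyl}]
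Let $o$ be the flat orientation line bundle of $E_u$. Let $F_k$ be the complexification of $\bigwedge^k(\ker\alpha)\otimes o$, with the flow induced by $T\varphi$. The form $d\alpha$ identifies $\ker\alpha$ with its dual, and $E_s$ with $E_u^*$. By \cite{DZ16}, and \cite{BWS} in the non-orientable case,
\begin{equation}\label{eq factor}
\zeta=\prod_{k=0}^{2d}\zeta_k^{(-1)^{k+d}},
\end{equation}
where $\zeta_k$ is an entire function whose zeros are the resonances on $F_k$.

The bundle $F_k$ is the sum of the complexifications of $\bigwedge^iE_u\otimes\bigwedge^jE_s\otimes o$, for $i+j=k$. Note that $m_t$ is bounded below by a positive constant. So if $i<d$, the norm of $T\varphi_t$ on $\bigwedge^iE_u$ is at most $CJ_t/m_t$. If $j>0$, its norm on $\bigwedge^jE_s$ is at most $C/m_t$. Hence all summands with $(i,j)\neq(d,0)$ are subordinate. The remaining summand $\bigwedge^dE_u\otimes o$ has a canonical unit section $e$, which is as in part (c) of Theorem \ref{thm bundle}.

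So the zeros of $\zeta_d$ with $\Real s>\sigma$ are Weyl distributed, and every other $\zeta_k$ has finitely many such zeros. The claim follows from \eqref{eq factor}.
\end{proof}

\subsection{Flows with the same periods}

\begin{theorem}\label{thm inverse}
Suppose that two contact Anosov flows, on $N_1$ and $N_2$, satisfy the gap condition and have the same primitive periods, with multiplicities. Then $\dim N_1=\dim N_2$, $\vol(N_1)=\vol(N_2)$ and $h_{\mu_1}=h_{\mu_2}$.
\end{theorem}

\begin{proof}
The flows have the same function $\zeta$. Choose $\sigma_i$ in the interval $(\beta_1,\beta_0)$ of the $i$th flow. We may assume that $\sigma_2\leq\sigma_1$. Let $Z^i$ be the multiset of zeros of $\zeta$ with $\Real s>\sigma_i$, so that $Z^1\subset Z^2$. Write $\dim N_i=2d_i+1$.

Theorem \ref{thm Weyl} gives $d_1\leq d_2$. Applying \eqref{eq factor} and Theorem \ref{thm bundle}(a) to the first flow, we get $\#Z^2_T=O(T^{d_1+1})$. So $d_1=d_2$.

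Now $Z^1$ makes up a positive proportion of $Z^2$. By \eqref{eq Weyl conc} for both flows, $h_{\mu_1}=h_{\mu_2}$. In particular $h_{\mu_2}/2>\sigma_1$, so \eqref{eq Weyl conc} for the second flow gives $\#Z^1_T/\#Z^2_T\to1$. Hence $c_{N_1}=c_{N_2}$, and the volumes are equal.
\end{proof}

\section{Transfer operators modulo compact operators}\label{sec compact}

We recall the analytic input from \cite{FT23, FT24}, collect some facts on groups of operators, and prove Theorem \ref{thm bundle}(a). We write $[L]$ for the class of a bounded operator $L$ modulo compact operators. The norm and the spectrum of $[L]$ are the essential norm and the essential spectrum of $L$.

\subsection{The spaces of Faure and Tsujii}\label{sec FT}

For $\rho=(x,\eta)\in T^*N$, let $\omega:=\eta(X)$. We write $\langle\eta\rangle:=(1+|\eta|^2)^{1/2}$. Faure and Tsujii construct smooth functions $\psi_\rho$ on $N$ such that
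\begin{equation}\label{eq resolution}
u=\int_{T^*N}(u,\psi_\rho)_{L^2}\,\psi_\rho\,d\rho,
\end{equation}
where $d\rho$ is a constant multiple of the symplectic volume. The function $\psi_\rho$ is a \emph{wave packet at $\rho$}. This means that, in flow box coordinates centred at $x$, it is the plane wave of frequency $\eta$ times an $L^2$-normalised dilate of a Schwartz function, the \emph{profile}. The scale of the dilation is $\langle\eta\rangle^{-1/2}$ transversally to the flow, and is bounded along the flow. The profiles of the $\psi_\rho$ form a bounded set of Schwartz functions.

The Hilbert space $\cH\subset\mathcal{D}'(N)$ is the completion of $C^\infty(N)$ in the norm
\[
\|u\|^2=\int_{T^*N}w(\rho)^2\,|(u,\psi_\rho)_{L^2}|^2\,d\rho .
\]
The weight $w$ is temperate: $w(\rho')/w(\rho)$ is polynomially bounded in the distance from $\rho$ to $\rho'$, measured in units of the size of the packets. Inner products of wave packets decay faster than any power of that distance. So Schur's test gives the following, for any family $\psi'_\rho$ of wave packets. The maps
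\begin{equation}\label{eq Schur}
\begin{aligned}
\cH&\to L^2(T^*N), & u&\mapsto w(\rho)(u,\psi'_\rho)_{L^2};\\
L^2(T^*N)&\to\cH, & g&\mapsto\int g(\rho)w(\rho)^{-1}\psi'_\rho\,d\rho
\end{aligned}
\end{equation}
have norms bounded by the supremum of a fixed Schwartz seminorm of the profiles. For a single $\rho$, the functional $u\mapsto w(\rho)(u,\psi'_\rho)_{L^2}$ has norm bounded by this seminorm of the profile of $\psi'_\rho$.

For $R>0$, consider the neighbourhood
\[
\Omega_R:=\bigl\{(x,\eta)\in T^*N;\ |\eta-\omega\alpha_x|\leq R\langle\eta\rangle^{1/2}\bigr\}
\]
of the trapped set $\R\alpha$. Define $Q_Ru$ by restricting the integral \eqref{eq resolution} to $\Omega_R$. Let $U_tu:=u\circ\varphi_{-t}$.

\begin{theorem}[Faure--Tsujii]\label{thm FT}
Let $\Lambda>0$, and let $\cW$ be a finite set of smooth real functions on $N$. The weight $w$ can be chosen so that the following hold.
\begin{enumerate}
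\item[(a)] The operators $U_t$ form a strongly continuous group on $\cH$. There is a $C>0$ such that for every $t>0$, there is an $R$ with $\|U_t(1-Q_R)\|\leq Ce^{-\Lambda t}$.
\item[(b)] Let $W\in\cW$, and let $I$ be a compact interval in $(\gamma_1^+(W),\gamma_0^-(W))$ or in $(\gamma_0^+(W),\infty)$. In the strip $\Real s\in I$, the spectrum of $-X+W$ on $\cH$ consists of finitely many eigenvalues of finite multiplicity, and the resolvent is uniformly bounded outside a compact set.
\item[(c)] If $W\in\cW$ and $\gamma_1^+(W)<\sigma<\gamma_0^-(W)$, then the resonances of $-X+W$ with $\Real s>\sigma$ satisfy \eqref{eq Weyl count}.
\end{enumerate}
\end{theorem}

Part (a) is the group property and the decay estimate away from the trapped set in \cite{FT23}. Parts (b) and (c) are the band theorem and the Weyl law for an isolated band in \cite{FT24}, for the trivial line bundle and the vector field $-X$. The Weyl law is stated there for windows of imaginary parts, and (c) follows by summation.

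We also use the Gearhart--Pr\"uss theorem \cite{Pruss}: if $A$ generates a strongly continuous semigroup on a Hilbert space, and its resolvent exists and is bounded on the line $\Real s=\sigma$, then the spectrum of $e^A$ misses the circle $|z|=e^\sigma$. Apply this after splitting off the finitely many eigenvalues in (b). We find that, for $W\in\cW$, every $z$ in the spectrum of $[e^{-X+W}]$ satisfies
\begin{equation}\label{eq scalar ess}
\log|z|\leq\gamma_1^+(W)\qquad\text{or}\qquad\gamma_0^-(W)\leq\log|z|\leq\gamma_0^+(W).
\end{equation}

\subsection{Two estimates}

Write $\|f\|_K:=\sum_{j=0}^K\sup|X^jf|$. These norms are invariant under the flow.

\begin{lemma}\label{lem mult}
Multiplication by $f\in C^\infty(N)$ is bounded on $\cH$. There are $K\geq 1$ and $C>0$, independent of $f$, such that $\|[f]\|\leq C\|f\|_K$.
\end{lemma}

\begin{proof}
The function $f\psi_\rho$ is a wave packet at $\rho$. In its profile, each transversal derivative of $f$ comes with a factor $\langle\eta\rangle^{-1/2}$. So for some $K$, the seminorm used in \eqref{eq Schur} is at most
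\begin{equation}\label{eq seminorm}
C\bigl(|f(x)|+\|Xf\|_{K-1}\bigr)+C_f\langle\eta\rangle^{-1/2}.
\end{equation}
Multiply \eqref{eq resolution} by $f$. The integral over $|\eta|\leq r$ defines a compact operator. By \eqref{eq Schur}, the remaining integral defines an operator of norm at most $C\|f\|_K+C_fr^{-1/2}$. Now let $r\to\infty$.
\end{proof}

Let $\cC$ be the algebra of functions $f$ for which $f,Xf,\ldots,X^Kf$ are continuous, with the norm $\|\cdot\|_K$. Mollification in flow boxes shows that $C^\infty(N)$ is dense in $\cC$, and the same holds for every other value of $K$. So $f\mapsto[f]$ extends to a bounded homomorphism on $\cC$, and
\begin{equation}\label{eq covariance}
[U_t][f]=[f\circ\varphi_{-t}][U_t]\qquad\text{for all } f\in\cC.
\end{equation}
We use the same notation for matrices with entries in $\cC$.

Vectors $u_1,\ldots,u_m\in\cH$ in the domain of $X$ form a \emph{$T$-family with constants $C_1,C_2$} if, for all $c_j\in\C$ and some $\omega_j\in[-T,T]$,
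\[
\Bigl\|\sum_jc_ju_j\Bigr\|^2\leq C_1\sum_j|c_j|^2\qquad\text{and}\qquad\|(X+i\omega_j)u_j\|\leq C_2 .
\]

\begin{lemma}\label{lem count}
The operator $Q_R$ is compact from the domain of $X$, with the graph norm, to $\cH$. For $f\in C^\infty(N)$, $T\geq1$ and every $T$-family,
\[
\sum_{j=1}^m\|Q_R(fu_j)\|^2\leq C_RC_1\bigl(\|f\|_{L^2}^2+\|Xf\|_{K-1}^2\bigr)T^{d+1}+C'\bigl(T^d+mT^{-2}\bigr).
\]
Here $C_R$ depends only on $R$, and $C'$ only on $R$, $f$, $C_1$ and $C_2$.
\end{lemma}

\begin{proof}
Write $Q_R=Q'+Q''$, by splitting $\Omega_R$ into the parts where $|\omega|\leq2T$ and $|\omega|>2T$. The functions $(X-i\omega)\psi_\rho$ are wave packets with bounded profiles, and $X$ is skew-symmetric on $L^2(N,\mu)$. So by \eqref{eq Schur}, for all $\nu\in\R$,
\[
\bigl\|(\omega+\nu)\,w(\rho)(v,\psi_\rho)_{L^2}\bigr\|_{L^2(T^*N)}\leq C\bigl(\|(X+i\nu)v\|+\|v\|\bigr).
\]
If $|\nu|\leq T$, it follows that
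\begin{equation}\label{eq high}
\|Q''v\|\leq CT^{-1}\bigl(\|(X+i\nu)v\|+\|v\|\bigr).
\end{equation}
Since $Q'$ is compact, this proves the first claim. Taking $v=fu_j$ and $\nu=\omega_j$ in \eqref{eq high}, we get $\sum_j\|Q''(fu_j)\|^2\leq C'mT^{-2}$.

By the first condition on the family and \eqref{eq seminorm}, we have for each $\rho$,
\[
\sum_jw(\rho)^2|(u_j,\bar f\psi_\rho)_{L^2}|^2\leq CC_1\bigl(|f(x)|^2+\|Xf\|_{K-1}^2+C_f^2\langle\eta\rangle^{-1}\bigr).
\]
For fixed $x$ and $\omega$, the slice of $\Omega_R$ has volume $O((1+|\omega|)^d)$. Integrating over $x\in N$ and $|\omega|\leq 2T$, we obtain the required bound for $\sum_j\|Q'(fu_j)\|^2$.
\end{proof}

\subsection{Groups on Hilbert spaces}

The next three lemmas are known. The first is proved in \cite{Haase}, the second is Schur triangularisation, and the third is a version of Keldysh's theorem (see \cite{Markus}). We prove them in the forms that we need.

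\begin{lemma}\label{lem skew}
Let $A$ generate a strongly continuous group on a Hilbert space, with $\|e^{tA}\|\leq Ce^{\kappa|t|}$. Let $\kappa'>\kappa\geq 0$. For an equivalent inner product, $A=iH+D$ with $H$ self-adjoint and $\|D\|\leq\kappa'$.
\end{lemma}

\begin{proof}
The formula $\|u\|_*^2=\int_\R\|e^{tA}u\|^2e^{-2\kappa'|t|}\,dt$ defines an equivalent Hilbert norm, for which $\|e^{tA}\|_*\leq e^{\kappa'|t|}$. So $|\Real(Au,u)_*|\leq\kappa'\|u\|_*^2$ on the domain of $A$. This quadratic form is represented by a bounded self-adjoint operator $D$. Then $A-D$ is skew-symmetric and generates a group, so it is skew-adjoint.
\end{proof}

\begin{lemma}\label{lem triangular}
Let $A=iH+D$, with $H$ self-adjoint and $D$ bounded. Consider a finite-dimensional invariant subspace of the domain of $A$, with eigenvalues $s_1,\ldots,s_m$. It has an orthonormal basis $u_1,\ldots,u_m$ such that
\[
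(e^{tA}u_j,u_j)=e^{ts_j},\qquad\Real s_j=\Real(Du_j,u_j),\qquad\|(A-i\Imag s_j)u_j\|\leq3\|D\|.
\]
\end{lemma}

\begin{proof}
Choose an orthonormal basis in which $A$ is upper triangular. The two equalities are then clear. If $k<j$, then $(u_j,Au_k)=0$, so
\[
(Au_j,u_k)=(Au_j,u_k)+(u_j,Au_k)=((D+D^*)u_j,u_k).
\]
Hence $\|(A-s_j)u_j\|\leq2\|D\|$. Finally, $|\Real s_j|\leq\|D\|$.
\end{proof}

\begin{lemma}\label{lem Keldysh}
Let $H$ be self-adjoint with compact resolvent. For a bounded operator $D$, let $n_D(T)$ be the number of eigenvalues of $iH+D$ with $|\Imag s|\leq T$. Suppose that $n_0$ is polynomially bounded, and let $c,\nu>0$. Then $n_D(T)\sim cT^\nu$ if and only if $n_0(T)\sim cT^\nu$.
\end{lemma}

\begin{proof}
Let $A:=iH+D$. Choose an integer $k>\nu/2$ such that the resolvent of $H$ lies in the Schatten class of order $2k$. As $r\to\infty$,
\[
(r\pm A)^{-1}=(r\pm iH)^{-1}\bigl(1+O(1/r)\bigr),
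\]
with the error measured in the operator norm. By H\"older's inequality for Schatten norms,
\[
\Tr\bigl((r-A)^{-k}(r+A)^{-k}\bigr)=\bigl(1+O(1/r)\bigr)\Tr\bigl((r^2+H^2)^{-k}\bigr).
\]
By Lidskii's theorem, the left hand side is the sum of $(r^2-s^2)^{-k}$ over the eigenvalues $s$ of $A$. As $|\Real s|\leq\|D\|$, we have $r^2-s^2=(r^2+(\Imag s)^2)(1+O(1/r))$, uniformly in $s$. Therefore
\[
\int(r^2+T^2)^{-k}\,dn_D(T)\sim\int(r^2+T^2)^{-k}\,dn_0(T).
\]
The claim follows from Karamata's Tauberian theorem for Stieltjes transforms; see Section 1.7 of \cite{BGT}.
\end{proof}

\subsection{Resonances as eigenvalues}

To prove Theorem \ref{thm bundle}, we may assume that $F=N\times\C^r$. Indeed, we can add a complementary bundle, with the flow given by $e^{-ct}$ times a unitary parallel transport. For $c$ large, this summand is subordinate and has no resonances with $\Real s>\sigma$.

Then $A=-X+a$ for a smooth matrix function $a$. By Lemma \ref{lem mult}, it generates a strongly continuous group on $\cH^r$, and $e^{tA}=M_tU_t$ for smooth invertible matrix functions $M_t$. Let $\kappa:=\sup\|a\|$, so that $\sup\|M_t\|\leq e^{\kappa t}$ for $t \geq 0$. Because $e^{tA}$ commutes with $A$, the function $Y=M_t$ satisfies
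\begin{equation}\label{eq transport}
XY=aY-Y(a\circ\varphi_{-t}).
\end{equation}
Repeated differentiation shows that every continuous solution of \eqref{eq transport} satisfies
\begin{equation}\label{eq CK}
\|Y\|_K\leq C\sup\|Y\|,
\end{equation}
with $C$ independent of $t$. The same holds for solutions of $XY=(a\circ\varphi_{-t})Y-Ya$, the equation satisfied by $M_t^{-1}$.

In particular, $\|[M_t]\|\leq Ce^{\kappa t}$. Combining this with Theorem \ref{thm FT}(a), we see that for every $t>0$, there are $R$, $C_t$ and a finite-rank operator $G$ such that
\begin{equation}\label{eq LY}
\|e^{tA}u\|\leq Ce^{(\kappa-\Lambda)t}\|u\|+C_t\|Q_Ru\|+\|Gu\|
\end{equation}
for all $u\in\cH^r$. Again $C$ is independent of $t$.

\begin{lemma}\label{lem discrete}
\begin{enumerate}
\item[(a)] In the half-plane $\Real s>\kappa-\Lambda$, the spectrum of $A$ on $\cH^r$ is discrete and coincides with the resonances of $\Phi$, with multiplicities.
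\item[(b)] Let $I\subset(\kappa-\Lambda,\infty)$ be an open interval such that the spectrum of $[e^A]$ misses the annulus $\log|z|\in I$. Then the spectrum of $e^A$ in this annulus consists of isolated eigenvalues of finite multiplicity. In particular, only finitely many resonances have their real part in any given compact subset of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cR:=(s_0-A)^{-1}$, for a large real $s_0$. By Lemma \ref{lem count}, $Q_R\cR$ is compact, so $\|[e^{tA}\cR]\|\leq Ce^{(\kappa-\Lambda)t}$. The map $t\mapsto e^{tA}\cR$ is norm continuous. Hence
\[
b(s):=\int_0^\infty e^{-st}[e^{tA}\cR]\,dt
\]
is holomorphic for $\Real s>\kappa-\Lambda$, and commutes with $[\cR]$. Put $y:=s_0-s$, so that $1-y\cR=(s-A)\cR$. The equality $(1-y[\cR])b(s)=[\cR]^2$ holds for large $\Real s$, and therefore on the whole half-plane. So $1+y[\cR]+y^2b(s)$ is the inverse of $1-y[\cR]$.

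By the analytic Fredholm theorem, $(s-A)^{-1}$ is meromorphic on the half-plane, with poles of finite rank. On smooth sections, it agrees with the continuation that defines the resonances. Smooth sections are dense in $\cH^r$, so the ranks of the residues agree. This proves (a).

In the annulus in (b), the operator $e^A-z$ is Fredholm. If it is not invertible, then it has a kernel or a cokernel. By the spectral mapping theorem for point and residual spectra (Section IV.3 of \cite{EN}), we then have $z=e^s$ for some $s$ in the spectrum of $A$. By (a), this happens for only countably many $z$. So the analytic Fredholm theorem applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bundle}(a)]
Take $\Lambda>\kappa-\sigma$. Apply Lemma \ref{lem skew} to $A$ on $\cH^r$, and Lemma \ref{lem triangular} to the sum of the generalised eigenspaces of the points of $Z_T$. This gives $m=\#Z_T$ vectors $u_j$, whose components are $T$-families with constants independent of $T$. They satisfy $\|e^{tA}u_j\|\geq ce^{t\sigma}$ for all $t\geq0$, with a fixed $c>0$. For one large value of $t$, the estimate \eqref{eq LY} therefore gives
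\[
1\leq C\bigl(\|Q_Ru_j\|^2+\|Gu_j\|^2\bigr).
\]
Sum over $j$ and use Lemma \ref{lem count} with $f=1$. We get $m\leq C(T^{d+1}+mT^{-2})$, so $m=O(T^{d+1})$.
\end{proof}

\section{The leading band}\label{sec band}

We now prove parts (b) and (c) of Theorem \ref{thm bundle}. We keep the assumption that $F=N\times\C^r$, and fix $\sigma\in(\beta_1,\beta_0)$.

\subsection{The scalar model}

The function $\theta\mapsto\gamma_0^-(\theta V)-\gamma_1^+(\theta V)$ is concave. It is positive at $\theta=1$ by the gap condition, and at $\theta=1/2$ by the Anosov property. So it has a lower bound $g_0\in(0,1]$ on $[1/2,1]$. Let $\delta>0$ be any number such that
\[
4\delta<g_0\qquad\text{and}\qquad\beta_1+3\delta<\sigma<\beta_0-3\delta .
\]
Choose a smooth real function $W$ with $\sup|W-V|\leq\delta$, and a partition $1/2=\theta_0<\cdots<\theta_l=1$ with $(\theta_{i+1}-\theta_i)\sup|W|<g_0/8$. Let $\cH$ be given by Theorem \ref{thm FT}, for $\cW=\{\theta_0W,\ldots,\theta_lW\}$ and
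\[
\Lambda>\kappa+\sup|W|+|\beta_1|+1 .
\]
Write $L_\theta:=e^{-X+\theta W}$, so that $L_\theta^n=e^{\theta S_nW}U_n$.

If an idempotent $q$ commutes with an element $b$ of a Banach algebra, then the \emph{spectrum of $b$ on $q$} is the spectrum of $bq$ in the corner algebra with unit $q$. Negative powers of $bq$ are taken in that corner.

\begin{proposition}\label{prop idempotent}
In the algebra of bounded operators on $\cH$ modulo compact operators, there is an idempotent $p$ with the following properties.
\begin{enumerate}
\item[(a)] It commutes with $[U_1]$, and with $[f]$ for all $f\in\cC$.
\item[(b)] The spectrum of $[L_{1/2}]$ lies in $|\log|z||\leq\delta/2$ on $p$, and in $\log|z|\leq-3\delta$ on $1-p$.
\item[(c)] The spectrum of $[L_1]$ lies in $\log|z|\geq\beta_0-\delta$ on $p$, and in $\log|z|\leq\beta_1+\delta$ on $1-p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The interval $I_i:=(\gamma_1^+(\theta_iW),\gamma_0^-(\theta_iW))$ has length at least $g_0/2$. By \eqref{eq scalar ess}, the corresponding annulus splits the spectrum of $b_i:=[L_{\theta_i}]$. Let $p_i$ be the Riesz idempotent of the outer part.

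To show that $p_i$ satisfies (a), we use an argument from the theory of weighted shift operators \cite{Mather, CL}. By \eqref{eq covariance}, for $f\in\cC$ and $n\geq1$,
\[
\begin{split}
(1-p_i)[f]p_i&=b_i^n(1-p_i)\,[f\circ\varphi_n]\,(b_ip_i)^{-n};\\
p_i[f](1-p_i)&=(b_ip_i)^{-n}\,[f\circ\varphi_{-n}]\,b_i^n(1-p_i).
\end{split}
\]
The middle factors on the right are bounded uniformly in $n$. The product of the norms of the outer factors tends to zero, by the spectral radius formula. So $p_i$ commutes with $[f]$. It then also commutes with $[U_1]=[e^{-\theta_iS_1W}]b_i$.

Next we show that $p_{i+1}=p_i$. We have
\[
b_{i+1}^n=[e^{(\theta_{i+1}-\theta_i)S_nW}]\,b_i^n .
\]
By \eqref{eq CK} in the scalar case, the first factor and its inverse have norms at most $Ce^{ng_0/8}$. Let $\tau$ be the midpoint of $I_i$, which is at distance at least $g_0/4$ from the endpoints. It follows that the spectrum of $b_{i+1}$ lies outside the circle $|z|=e^\tau$ on $p_i$, and inside it on $1-p_i$. So $p_i$ is the Riesz idempotent of $b_{i+1}$ for $|z|>e^\tau$. Since $\tau\in I_{i+1}$, it equals $p_{i+1}$.

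Let $p$ be the common value of the $p_i$. Then (b) and (c) follow from \eqref{eq scalar ess}, because $\gamma_0^\pm(V/2)=0$ and $\gamma_1^+(V/2)\leq-g_0$.
\end{proof}

By Lemma \ref{lem discrete}(b), there is a $\delta'\in(\delta,2\delta)$ such that the spectrum of $L_{1/2}$ misses the two circles $\log|z|=\pm\delta'$. Let $P_0$ be its Riesz projection for the annulus between them. Then $[P_0]=p$. Our \emph{scalar model} is the restriction $A_0$ of $-X+W/2$ to $\cH_0:=P_0\cH$. It generates a group with $\|e^{tA_0}\|\leq Ce^{2\delta|t|}$. By Lemma \ref{lem skew}, there is an equivalent Hilbert norm $\|\cdot\|_*$ on $\cH_0$ for which
\begin{equation}\label{eq A0}
A_0=iH+D_0,\qquad H=H^*,\qquad\|D_0\|_*\leq3\delta .
\end{equation}

We have $P_0=e^{-tA_0}P_0e^{t(-X+W/2)}$. Applying \eqref{eq LY} to $-X+W/2$ with $t$ large, we find that for every $\varepsilon>0$, there are $R$, $C$ and a finite-rank operator $G$ such that
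\begin{equation}\label{eq P0}
\|P_0u\|_*\leq\varepsilon\|u\|+C\|Q_Ru\|+\|Gu\|\qquad\text{for all }u\in\cH .
\end{equation}

\begin{lemma}\label{lem H}
The operator $H$ has compact resolvent, and the number of its eigenvalues in $[-T,T]$ is asymptotic to $c_NT^{d+1}$.
\end{lemma}

\begin{proof}
Take $m$ orthonormal vectors, each lying in a spectral subspace of $H$ for a subinterval of $[-T,T]$ of length at most $1$. They form a $T$-family, with constants independent of $m$ and $T$. By \eqref{eq P0} with $\varepsilon$ small, and Lemma \ref{lem count} with $f=1$, we have $m\leq C(T^{d+1}+mT^{-2})$. So the spectral subspace for $[-T,T]$ has dimension $O(T^{d+1})$.

Up to finitely many, the eigenvalues of $A_0$ are the resonances of $-X+W/2$ with $\Real s>-\delta'$. The claim now follows from Theorem \ref{thm FT}(c) and Lemma \ref{lem Keldysh}.
\end{proof}

\subsection{Comparison with the scalar model}

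In the setting of Theorem \ref{thm bundle}(c), let $\Pi$ be the projection onto $\C e$ along $F'$. In the setting of part (b), let $\Pi:=0$. Invariance of the splitting means that $\Pi M_t=M_t(\Pi\circ\varphi_{-t})$, so $X\Pi=a\Pi-\Pi a$. Hence all derivatives $X^j\Pi$ are continuous. Although $\Pi$ need not act on $\cH^r$, the idempotent $[\Pi]$ is therefore defined. The elements $[\Pi]$, $p$ and $[e^A]$ commute with each other.

\begin{lemma}\label{lem ess}
The spectrum of $[e^A]$ lies in $\log|z|\geq\beta_0-2\delta$ on $[\Pi]p$, and in $\log|z|\leq\beta_1+2\delta$ on $1-[\Pi]p$.
\end{lemma}

\begin{proof}
All matrix functions in this proof satisfy \eqref{eq CK}, applied with $a$ replaced by $a-W/2$ or $a-W$. First,
\[
[e^A]^n(1-[\Pi])=[e^{-S_nW/2}(1-\Pi)M_n]\,[L_{1/2}]^n .
\]
The kernel of $\Pi$ is subordinate, so the first factor on the right has norm at most $Ce^{n\delta/2}\max(J_n^{1/2}/m_n)$. By Proposition \ref{prop idempotent}(b), the spectral radius of $[e^A]$ on $1-[\Pi]$ is at most $e^{\beta_1+\delta}$.

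Next, put $Y_n:=e^{-S_nW}\Pi M_n$ and $Y_n':=e^{S_nW}M_n^{-1}\Pi$. The flow multiplies $e$ by $J_n$, so $[Y_n]$ and $[Y_n']$ have norms at most $Ce^{n\delta}$. We have
\[
[e^A]^n[\Pi]=[Y_n][L_1]^n,\qquad Y_nY_n'=\Pi,\qquad Y_n'Y_n=\Pi\circ\varphi_{-n}.
\]
By the first equality and Proposition \ref{prop idempotent}(c), the spectral radius of $[e^A]$ on $[\Pi](1-p)$ is at most $e^{\beta_1+2\delta}$. By all three equalities and \eqref{eq covariance}, the inverse of $[e^A]^n$ on $[\Pi]p$ is $([L_1]p)^{-n}[Y_n']$. The exponential growth rate of its norm is at most $-\beta_0+2\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bundle}(b)]
Now $\Pi=0$, so the spectral radius of $[e^A]$ is less than $e^\sigma$. The real parts of the resonances are bounded above, so the claim follows from Lemma \ref{lem discrete}(b).
\end{proof}

From now on, we are in the setting of part (c). By Lemmas \ref{lem discrete} and \ref{lem ess}, there is a $\sigma'\in(\sigma-\delta,\sigma+\delta)$ such that the spectrum of $e^A$ misses the circle $|z|=e^{\sigma'}$. Let $P$ be the Riesz projection for the exterior of this circle, so that $[P]=[\Pi]p$. Let $A_+$ be the restriction of $A$ to $\cH_+:=P\cH^r$. Its eigenvalues agree with $Z$ up to finitely many points.

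We call two generators \emph{stably similar} if they become similar after we add to each of them the zero operator on some finite-dimensional space.

\begin{proposition}\label{prop model}
For every $\varepsilon>0$, there is a smooth real function $g$ on $N$ with
\[
\Bigl|\int_Ng\,d\mu-h_\mu/2\Bigr|\leq\delta+\varepsilon
\]
and the following property. For every $n\geq1$, the operator $A_+$ is stably similar to $A_0+B$, where $B$ is bounded and
\[
\bigl\|[B-P_0g_n]\bigr\|_*\leq\varepsilon,\qquad\text{with}\quad g_n:=\tfrac1nS_ng .
\]
Here $B$ acts on the sum of $\cH_0$ and a finite-dimensional space, to which $A_0$ and $P_0g_n$ are extended by zero.
\end{proposition}

\begin{proof}
The section $e$ satisfies $Ae=Ve$, so all derivatives $X^je$ are continuous. Let $\varepsilon'\in(0,\varepsilon)$ be small. Choose a smooth real function $g$ with $\|g-(V-W/2)\|_K\leq\varepsilon'$. Its integral is then as claimed. Choose a smooth section $v_0$ so close to $e$ in the norm $\|\cdot\|_{K+1}$ that $\Pi v_0=\chi_0e$, where $\chi_0$ has no zeros and $\|X\chi_0/\chi_0\|_K\leq\varepsilon'$.

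The smooth function $k_n:=\frac1n\int_0^nS_tg\,dt$ satisfies $Xk_n=g-g_n$. Put $v:=e^{k_n}v_0$ and $\chi:=e^{k_n}\chi_0$, and define
\[
\Theta\colon\cH_0\to\cH_+,\qquad\Theta u:=P(uv).
\]
Then $[\Theta]=[\chi e]p$. Writing $\Pi=e\otimes e^*$, we see that $[\chi^{-1}e^*]p$ is an inverse of $[\Theta]$. So $\Theta$ is Fredholm.

The operator $\Theta$ maps the domain of $A_0$ into the domain of $A_+$. By the Leibniz rule,
\[
(A_+\Theta-\Theta A_0)u=P\bigl(u\,(Av-\tfrac12Wv)\bigr),
\]
which is a bounded operator in $u$. Since $\Pi$ commutes with $A$, we have
\[
\Pi\bigl(Av-\tfrac12Wv\bigr)=\phi\,\chi e,\qquad\text{where}\quad\phi:=V-\tfrac12W-X\chi/\chi .
\]
Thus
\begin{equation}\label{eq intertwine}
[A_+\Theta-\Theta A_0]=[\Theta][\phi]p,\qquad\text{and}\qquad\|\phi-g_n\|_K\leq2\varepsilon' .
\end{equation}

Add a finite-dimensional space to $\cH_0$ or to $\cH_+$, so that $\Theta$ has index zero. Then a finite-rank perturbation $\tilde\Theta$ of $\Theta$ is invertible. Because invertibility is an open condition, we may take the perturbation to be a sum of operators $u\mapsto(u,y)_*\,y'$, with $y$ in the domain of $A_0^*$ and $y'$ in the domain of $A_+$. This changes $A_+\Theta-\Theta A_0$ by a bounded operator of finite rank.

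Let $B:=\tilde\Theta^{-1}(A_+\tilde\Theta-\tilde\Theta A_0)$. Then $\tilde\Theta^{-1}A_+\tilde\Theta$ extends $A_0+B$. Both operators generate groups, so they are equal. By \eqref{eq intertwine}, we have $[B]=[\phi]p$, and hence $\|[B-P_0g_n]\|_*\leq C\varepsilon'$. The constant $C$ does not depend on $\varepsilon'$ or $n$, so it suffices to take $\varepsilon'\leq\varepsilon/C$.
\end{proof}

\subsection{The distribution of the eigenvalues}

The count \eqref{eq Weyl count} is now immediate. For \eqref{eq Weyl conc}, we average along the flow, as Sj\"ostrand \cite{Sjostrand} did for damped waves, and Faure and Tsujii \cite{FT24} did for their first band.

\begin{proof}[Proof of Theorem \ref{thm bundle}(c)]
Fix $\varepsilon>0$ and $n\geq1$, and let $g$ and $B$ be as in Proposition \ref{prop model}. Up to finitely many points, $Z$ is the spectrum of $iH+D_0+B$. Here $H$ and $D_0$ are extended by zero to the finite-dimensional summand. So \eqref{eq Weyl count} follows from Lemmas \ref{lem H} and \ref{lem Keldysh}.

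Let $s_1,\ldots,s_m$ be the eigenvalues of $iH+D_0+B$ with $|\Imag s_j|\leq T$, and let $u_1,\ldots,u_m$ be the orthonormal vectors given by Lemma \ref{lem triangular}. Their components in $\cH_0$ form a $T$-family. Both of its constants are independent of $T$, and $C_1$ is also independent of $n$. In what follows, operators on $\cH$ are applied to these components.

For numbers $y_j\geq0$, write $\operatorname{Av}(y_j):=\limsup_{T\to\infty}\frac1m\sum_jy_j$. If $G$ has finite rank, then $\sum_j\|Gu_j\|^2$ is bounded. So for every bounded operator $L$,
\begin{equation}\label{eq average}
\operatorname{Av}(\|Lu_j\|)\leq\|[L]\|.
\end{equation}

Let $\bar g:=\int_Ng\,d\mu$ and $f:=g_n-\bar g$. Since $\Real s_j=\Real((D_0+B)u_j,u_j)_*$, it follows from \eqref{eq A0}, \eqref{eq average} and Proposition \ref{prop model} that
\begin{equation}\label{eq real parts}
\operatorname{Av}\bigl(|\Real s_j-\bar g|\bigr)\leq3\delta+\varepsilon+\operatorname{Av}\bigl(\|P_0(fu_j)\|_*\bigr).
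\end{equation}
We have $\|f\|_K\leq2\|g\|_K$. So by Lemma \ref{lem mult} and \eqref{eq average}, $\operatorname{Av}(\|fu_j\|)$ is bounded independently of $n$. By \eqref{eq P0}, there are $R$ and $C$, independent of $n$, such that
\[
\operatorname{Av}\bigl(\|P_0(fu_j)\|_*\bigr)\leq\varepsilon+C\operatorname{Av}\bigl(\|Q_R(fu_j)\|\bigr).
\]
Since $m\sim c_NT^{d+1}$, Lemma \ref{lem count} and the Cauchy--Schwarz inequality bound the last term by
\[
C''\bigl(\|f\|_{L^2}+\|Xf\|_{K-1}\bigr),
\]
with $C''$ independent of $n$. As $n\to\infty$, the first norm tends to zero by the mean ergodic theorem. The second tends to zero because $Xf=(g-g\circ\varphi_{-n})/n$.

The left hand side of \eqref{eq real parts} does not depend on $n$. We conclude that
\[
\limsup_{T\to\infty}\frac1{\#Z_T}\sum_{s\in Z_T}|\Real s-h_\mu/2|\leq4\delta+3\varepsilon .
\]
The multiset $Z$ does not depend on $\delta$ or $\varepsilon$, which may be taken arbitrarily small. This proves \eqref{eq Weyl conc}.
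\end{proof}

\begin{remark}\label{rem no gap}
The gap condition provides a circle that separates the two parts of the essential spectrum in Lemma \ref{lem ess}. This is what lets us lift $[\Pi]p$ to a projection $P$ that commutes with $A$ exactly. Without the condition, the two parts may overlap. Our argument then still gives the upper bound in Theorem \ref{thm bundle}(a), but no lower bound on the number of zeros of $\zeta$.
\end{remark}

\section{Geodesic flows}\label{sec geodesic}

Let $M$ be a negatively curved manifold of dimension $n$. Its geodesic flow is a contact Anosov flow on the unit sphere bundle $N=S(TM)$. In this case $d=n-1$, the measure $\mu$ is the Liouville measure, and
\begin{equation}\label{eq vol SM}
\vol(N)=\vol(S^{n-1})\vol(M).
\end{equation}

\subsection{Pinched curvature}

\begin{lemma}\label{lem pinched}
If the sectional curvatures of $M$ lie in $[-\lambda_2^2,-\lambda_1^2]$, then
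\[
\beta_0\geq\tfrac12(n-1)\lambda_1\qquad\text{and}\qquad\beta_1\leq\tfrac12\bigl((n-2)\lambda_2-\lambda_1\bigr).
\]
In particular, \eqref{eq pinching} implies the gap condition.
\end{lemma}

\begin{proof}
By Riccati comparison, the principal curvatures of horospheres lie in $[\lambda_1,\lambda_2]$. So an unstable Jacobi field $Y$ satisfies $\lambda_1|Y|\leq|Y|'\leq\lambda_2|Y|$, and the singular values of $T\varphi_t|_{E_u}$ lie between $C^{-1}e^{\lambda_1t}$ and $Ce^{\lambda_2t}$. This gives the first inequality. For the second, note that $J_t/m_t^2$ is the product of the $n-2$ largest singular values, divided by the smallest one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm intro} and \eqref{eq vol formula}]
Combine Lemma \ref{lem pinched} and \eqref{eq vol SM} with Theorems \ref{thm inverse} and \ref{thm Weyl}.
\end{proof}

\begin{corollary}\label{cor finite}
Any family of sufficiently pinched manifolds of dimension at least three with a common length spectrum contains only finitely many diffeomorphism types. For every $\nu\in(0,1)$, it is precompact in the $C^{1,\nu}$-topology, modulo diffeomorphisms.
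\end{corollary}

\begin{proof}
By Theorem \ref{thm intro}, the dimension $n$ and the volume are constant in the family. So is the injectivity radius, which in negative curvature is half the shortest length. So is the topological entropy $h$, which is the exponential growth rate of the number of closed geodesics. We have $h\geq h_\mu\geq(n-1)\lambda_1$, so \eqref{eq pinching} gives
\[
\lambda_2\leq\frac{nh}{(n-1)(n-2)}.
\]
Hence the sectional curvatures are uniformly bounded. Packing balls along a minimising geodesic shows that the diameters are uniformly bounded as well. The claims now follow from the Cheeger--Gromov finiteness and compactness theorems \cite{Cheeger, Peters}.
\end{proof}

\subsection{Locally symmetric spaces and their perturbations}

\begin{example}
If $M$ has constant curvature $-1$, then $\beta_0=(n-1)/2$ and $\beta_1=(n-3)/2$. Write the eigenvalues of the Laplacian on functions as $\beta_0^2+r_j^2$. Up to finitely many, the zeros in Theorem \ref{thm Weyl} are the zeros $\beta_0\pm ir_j$ of the Selberg $\zeta$-function. So \eqref{eq vol formula} reduces to Weyl's law for the Laplacian.
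\end{example}

\begin{example}
Complex and quaternionic hyperbolic manifolds of nonconstant curvature, and Cayley hyperbolic manifolds, are not sufficiently pinched. But on every negatively curved locally symmetric space, $J_t$ is comparable to $e^{h_\mu t}$, so $\beta_1<\beta_0=h_\mu/2$. By subadditivity, $\beta_0$ is lower semicontinuous and $\beta_1$ is upper semicontinuous in the $C^2$-topology on metrics. So Theorems \ref{thm Weyl} and \ref{thm inverse} apply to all smooth metrics that are $C^2$-close to a negatively curved locally symmetric one.
\end{example}

\end{document}
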